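\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Zero-cycles and the automorphisms of an affine variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\text{\bf R}}
\def\P{\text{\bf P}}
\def\A{\text{\bf A}}
\def\Z{\text{\bf Z}}
\def\arrow{\rightarrow}
\def\qed{\ QED \vspace{.1in}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Mat}{Mat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}
\maketitle

Let $D$ be a smooth irreducible ample divisor on a smooth projective
variety $X$ over a field. We prove that every automorphism of the affine
variety $X-D$ extends to $X$, provided that the Chow group of zero-cycles
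on $X-D$ is nonzero over some extension field (Corollary \ref{chow}).
This hypothesis holds when $X$ has a rational point and $D$ has no
zero-cycle of degree 1. Over the real numbers, it holds when the real
locus of $X-D$ has a compact component. For instance, the polynomial
automorphisms of a compact symmetric space of rank one are its isometries.

The argument allows certain singularities on $D$. This lets us treat
all affine quadrics with anisotropic quadratic part, over all fields:
their automorphisms are affine-linear (Theorem \ref{quadric}).
In characteristic 2, the quadric at infinity may be nonregular,
or even nowhere smooth.

Totaro reached that conclusion for quadrics under two more hypotheses,
that the first Witt index is 1 and that the quadric at infinity is
regular \cite[Theorem 2.3]{Totaro}. He raised the general case as an
open problem. His criterion for extending automorphisms across $D$
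is that $D$ is not ruled, and it fails for the real $n$-sphere unless
$n$ is a power of 2. Cheltsov, Dubouloz, and Park found another
criterion, for log Fano pairs of Picard rank one in characteristic zero,
from the Noether--Fano inequality. Their theorem on the complement of a
smooth cubic surface without rational points is an earlier
example of the arithmetic rigidity studied here \cite[section 2]{CDP}.
Our criterion puts no condition on the Picard group, the equations
of $X$, or the characteristic.

There are two steps. Section \ref{cylinders} shows that an automorphism
which does not extend produces a cylinder in the affine cone over $D$.
The lines of that cylinder need not deform to $X-D$. But section
\ref{lines} shows that their number through a general point, which is 1,
is an intersection number that survives the deformation. So $X-D$
contains affine lines through its generic point over fields of
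relatively prime degrees. Sections \ref{extend} and \ref{quadrics} give
the applications, and section \ref{questions} discusses the limits of the method.

\section{Cylinders in the cone at infinity}
\label{cylinders}

In this section, we attach an additive group action to an isomorphism
that does not extend. Varieties are integral schemes, separated and of
finite type over a field $k$. A {\it pair} $(X,D)$ consists of a
projective variety $X$ of dimension $r\geq 1$ with $H^0(X,O)=k$ and an
ample effective Cartier divisor $D$ which is an integral scheme. We
write $U=X-D$ and $A=k[U]$. Let $\Sigma\subset D$ be the locus where $D$
is not smooth over $k$.

Let $S=\oplus_{j\geq 0}H^0(X,jD)$, let $\tau\in S_1$ be the equation of
$D$, and put
$$R=S/\tau S,\qquad Y=\Spec S,\qquad C=\Spec R.$$
We call $C$ the {\it cone at infinity}. Away from the vertex, $Y$ and $C$
are principal $G_m$-bundles over $X$ and $D$, and $U$ is the fiber
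$\{\tau=1\}$ in $Y$. For nonzero $a\in A$, let $\deg a$ be the least
$j$ with $a\in H^0(X,jD)$. The associated graded ring of $A$ is $R$.
It is a domain, being a subring of $\oplus H^0(D,O(jD))$. So
$-\deg$ extends to a valuation of $k(U)$, with value group $\Z$.

We say that $C$ {\it contains a principal cylinder} if $R[1/h]$ is a
polynomial ring $B[u]$ over a $k$-subalgebra $B$, for some nonzero
$h\in R$. By the local slice theorem, which holds in any characteristic
\cite[section 2]{Crachiola}, every affine variety with a nontrivial
$G_a$-action contains a principal cylinder. Kishimoto, Prokhorov, and
Zaidenberg related such cylinders to the geometry of $D$ \cite{KPZ}.
The proof below adapts the technique of taking the leading part of a
$G_a$-action \cite{DHM} to a flow which is only formal.

\begin{theorem}
\label{cyl}
Let $(X_1,D_1)$ and $(X_2,D_2)$ be pairs over $k$. Suppose that $C_1$
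contains no principal cylinder, and that $\Sigma_2$ has no point over
$k(D_1)$. Then every isomorphism $U_1\arrow U_2$ extends to an
isomorphism $X_1\arrow X_2$.
\end{theorem}

{\bf Proof. }
We have one ring $A$ with two degree functions. Choose
$y_1,\ldots,y_n\in A$, with $w_i=\deg_2 y_i>0$, whose leading forms
generate $R_2$. Every $a\in A$ is a polynomial in the $y_i$ of weighted
degree at most $\deg_2 a$. So $\deg_1\leq d\deg_2$ on $A$, where
$d=\max_i (\deg_1 y_i)/w_i>0$. Sending the class of $a$ in degree $j$ to
its class in degree $dj$ gives a ring homomorphism $R_2\arrow R_1$.
(Graded pieces of nonintegral degree are zero.) Its kernel
$\mathfrak p$ is a homogeneous prime other than the irrelevant ideal.
If $\mathfrak p=0$, then $\deg_1=d\deg_2$, and $d=1$ by comparing value
groups. Then $S_1=S_2$, and we are done by taking Proj. So suppose that
$\mathfrak p\neq 0$.

The homomorphism gives a $k(D_1)$-point of $D_2$, and hence $C_2$ is smooth
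at $\mathfrak p$. After renumbering, there are $n-r$ homogeneous relations
in $R_2$ whose Jacobian determinant with respect to $y_{r+1},\ldots,y_n$
is not in $\mathfrak p$. Lift them to relations in $A$ by adding terms of
lower degree, and let $\Delta\in A$ be the Jacobian determinant of the lifts.
Then $\deg_1\Delta=d\deg_2\Delta$. So the inequality
$\deg_1\leq d\deg_2$ remains true on $A'=A[1/\Delta]$.

The domain $A'$ has dimension $r$ and is a quotient of an \'etale
$k[y_1,\ldots,y_r]$-algebra, so it is itself \'etale. For $i\leq r$,
the translation $y_i\mapsto y_i+T$ of $\A^r$ therefore lifts uniquely to a
homomorphism
$$A'\arrow A'[[T]],\qquad a\mapsto \sum_{j\geq 0}\partial_{i,j}(a)T^j,$$
with $\partial_{i,0}=1$. By uniqueness,
$\partial_{i,j}\partial_{i,l}=\binom{j+l}{j}\partial_{i,j+l}$.
Solving the lifted relations for successive powers of $T$ by
Cramer's rule gives $\deg_2\partial_{i,j}(y_l)\leq w_l-jw_i$ for all $l$.
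It follows that $\deg_2\partial_{i,j}(a)\leq \deg_2 a-jw_i$, first on
$A$ and then, by a geometric series, on $A'$. Thus
\begin{equation}
\deg_1\partial_{i,j}(a)\leq d\deg_2 a-jdw_i\qquad (a\in A').
\tag{$*$}
\end{equation}

Let $\epsilon_i$ be the supremum of
$(\deg_1\partial_{i,j}(a)-\deg_1 a)/j$, over $j\geq 1$ and over $a$ in a
finite set consisting of $1/\Delta$ and lifts of homogeneous generators
of $R_1$. The product rule gives
$\deg_1\partial_{i,j}(a)\leq\deg_1 a+j\epsilon_i$ for all $a\in A'$.

We claim that $\epsilon_i>-dw_i$ for some $i\leq r$. Since
$R_2/\mathfrak p$ has dimension less than $r$, some nonzero weighted
homogeneous polynomial $\Phi(y_1,\ldots,y_r)$, say of degree $m$, has
$\deg_1\Phi<dm$. If the monomial $y^\alpha$ occurs in $\Phi$, then
$\partial_{1,\alpha_1}\cdots\partial_{r,\alpha_r}\Phi$ is a nonzero
constant. Hence
$0\leq \deg_1\Phi+\sum\alpha_i\epsilon_i<\sum\alpha_i(dw_i+\epsilon_i)$,
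which proves the claim.

Fix such an $i$. The $\partial_{i,j}$ induce operators of degree
$j\epsilon_i$ on the graded ring of $A'$ for $\deg_1$. That ring is
$R_1$ with the leading form of $\Delta$ inverted. The induced operators
satisfy the same product and composition rules. By $(*)$, all but
finitely many of them kill any given element, so they define a
$G_a$-action. Again by $(*)$, the supremum $\epsilon_i$ is attained, so
the action is nontrivial. Then $C_1$ contains a principal cylinder,
a contradiction.
\qed

\section{Counting affine lines}
\label{lines}

We now find an obstruction to the existence of a principal cylinder.
The index $\ind(Z)$ of a scheme of finite type over a field is the
greatest common divisor of the degrees of its closed points; it is 0 if
$Z$ is empty. For an affine variety $U$, let $\iota(U)$ be the greatest
common divisor of the degrees of the finite extensions $K/k(U)$ such that
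some nonconstant morphism $\A^1_K\arrow U_K$ sends 0 to the tautological
$K$-point of $U$.

These morphisms of bounded degree, taken up to rescaling $\A^1$, form a
closed subscheme of a weighted projective space over $k(U)$. Any point
of that scheme is represented by a morphism over its residue field, by
Hilbert's Theorem 90. The index of a projective scheme does not change
under purely transcendental extensions, by specialization of zero-cycles.
So in defining $\iota(U)$ we may replace $k(U)$ by a purely
transcendental extension. For a pair $(X,D)$, taking the point at infinity
of a curve shows that $\ind(D_{k(X)})$ divides $\iota(U)$.

\begin{theorem}
\label{count}
Let $(X,D)$ be a pair whose cone at infinity contains a principal
cylinder. Then $\iota(U)$ and $\ind(\Sigma_{k(D)})$ have greatest common
divisor 1. In particular, $\iota(U)=1$ if $D$ is smooth.
\end{theorem}

The proof takes up the rest of the section. We work on a space of
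approximate Laurent series solutions to the equations of $Y$. An
auxiliary polynomial records where the chosen equations degenerate, a
device suggested by Drinfeld's treatment of formal arcs
\cite{Drinfeld}. Multiple covers would normally make the count
fractional. Our way of keeping it integral is an algebraic analogue of
Fukaya and Ono's proposal in symplectic geometry \cite{FO}, carried out
by Bai and Xu \cite{BX}. No results from those papers are used.
We need only the basic properties of Chow groups
\cite[Chapters 1--3]{Fulton} and of equivariant Chow groups \cite{EG}.

If $\Sigma=D$, then $\ind(\Sigma_{k(D)})=1$. So we can assume that $C$ is
generically smooth. Choose homogeneous generators $x_1=\tau,x_2,\ldots,x_n$
of $S$, of degrees $w_i>0$. Let $I$ be the ideal of $Y$ in $\A^n$. We can
assume that its codimension $c=n-r-1$ is positive. At any point of $Y-0$,
the weights of the nonzero coordinates have greatest common divisor 1.
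So, for a large and divisible integer $m$, the forms of degree $m$ in $I$
have zero set $Y$ and generate $I$ along $Y-0$. Let $F$ be a column
vector whose $N$ entries are a basis for those forms.

Let $V=\Spec B[u]\subset C$ be a principal cylinder. After inverting an
element of $B$, the variety $V$ is smooth and the conormal bundle of
$Y$ is trivial on $V$, because $\operatorname{Frac}(B)[u]$ is a principal
ideal domain. Represent a basis by a column
$g=(g_1,\ldots,g_c)$ of elements of $I$. By Nakayama's lemma, there are a
polynomial $h$ and an $N\times c$ polynomial matrix $\Gamma$ with
$$V=C\cap\{h\neq 0\},\qquad hI\subset (g_1,\ldots,g_c),\qquad hF=\Gamma g.$$
Put $g_0=x_1$. Then $g_0,\ldots,g_c$ define $V$ in $\{h\neq 0\}$.

Let $\Mat$ be the affine space of $c\times N$ matrices $\Xi$, and define
$$\rho(x,\Xi)=\det(\Xi\,\Gamma(x)),\qquad
\Delta(x,\Xi)=\det\bigg(\Xi\,\frac{\partial F}{\partial(x_2,\ldots,x_{c+1})}\bigg).$$
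After renumbering $x_2,\ldots,x_n$, neither function vanishes identically
on $C\times\Mat$. Let $Y^\circ\subset Y\times \Mat$ and
$C^\circ\subset C\times\Mat$ be the open subsets where $h\rho\Delta\neq 0$.
Then $C^\circ$ is a variety of dimension $b=r+cN$, and it is the divisor of
$x_1$ on $Y^\circ$. Let $e$ be the degree in $u$ of $\rho$ on
$V\times\Mat$, and let $\delta$ bound the degrees in $u$ of the $x_i$ on $V$.

Fix integers $0\ll L_0\ll L\ll M$, each large in terms of everything
chosen before it. Write $t=s^{-1}$. Consider the affine space of triples
$(x,\Xi,p)$ of Laurent polynomials
$$x_i=\sum_{j=-M}^{w_i\delta}x_{i,j}s^j,\qquad
\Xi=\sum_{j=-M}^{0}\Xi_js^j,\qquad p=1+p_1s+\cdots+p_es^e.$$
Let $G_m$ act with weight $j$ on each coefficient of $s^j$. Let
$\mathcal A$ be the open subset where $x_{i,j}\neq 0$ for some $i$ and some
$j>0$. It has a separated geometric quotient by $G_m$, covered by the
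spectra of the weight-zero parts of the localizations at these $x_{i,j}$.

Choose $a\geq 0$ bounding the degree in $s$ of $\rho(x,\Xi)$, and
put $\lambda=x_{1,0}$. Define $J\subset\mathcal A$ by the following
conditions on points with values in a $k$-algebra $\Lambda$:
\begin{align}
x_1&\in\lambda+t^{L+1}\Lambda[t],\label{e1}\\
F(x)&\in t\Lambda[t]^N,\label{e2}\\
\Xi F(x)&\in t^{L+1}p\,\Lambda[t]^c,\label{e3}\\
t^{a+e}\rho(x,\Xi)&\in t^ep\,\Lambda[t].\label{e4}
\end{align}
For $j\geq e$, the polynomial $t^jp$ is monic of degree $j$ in $t$.
So $J$ is a closed invariant subscheme.

Let $H\subset J$ be the locally closed subscheme where all coordinates of
negative weight vanish and $h\rho\Delta$ is nonzero at the constant term
of $(x,\Xi)$. A point of $H$ gives a nonconstant polynomial curve
in $Y\cap\{x_1=\lambda\}$, and evaluation at $s=0$ maps $H$ to $Y^\circ$.
Let $E$ be the set of all coordinates of negative weight except the
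$x_{i,-j}$ with $i\leq c+1$ and $j\leq L$. Thus
$$|E|=(n+cN)M-(c+1)L.$$

\begin{lemma}
\label{eqns}
On some invariant open neighborhood $J'$ of $H$ in $J$, the subscheme
$H$ is defined by the coordinates in $E$. The morphism
$H/G_m\arrow Y^\circ$ is proper.
\end{lemma}

{\bf Proof. }
Let $\mathfrak n$ be the ideal of all coordinates of negative weight, on
the open subset of $J$ where $h\rho\Delta$ is nonzero at the constant term.
Work modulo $(E)+\mathfrak n^2$. By \eqref{e1}, the $x_{1,-j}$ vanish. The
vector $\Xi F(x)$ has degree at most $L$ in $t$, and so it is zero by
\eqref{e3}. Its coefficients of $t^L,\ldots,t$ give a block triangular
linear system in the remaining $x_{i,-j}$. Each diagonal block has
determinant $\Delta$ evaluated at the constant term, which is a unit. So
$\mathfrak n=(E)+\mathfrak n^2$. By Nakayama's lemma, we can take $J'$
to be the complement of the support of $\mathfrak n/(E)$.

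Next, \eqref{e4} forces $p=1$ when $(x,\Xi)$ is a constant point of
$Y^\circ$. So $H/G_m$ is closed in the weighted projective space over
$Y^\circ$ with coordinates $x_{i,j}$ and $p_j$ for $j>0$.
\qed

Let $\mathcal F_j$ be the coherent sheaf on $\mathcal A/G_m$ of functions
of weight $-j$. Let $P\arrow J/G_m$ be the restriction of the fiber
product of the schemes $\Proj\Sym\mathcal F_j$ for $1\leq j\leq M$.
This morphism is proper, and it is an isomorphism over the open set of free
orbits. Each coordinate $z\in E$, say of weight $-j$, gives a section
$\sigma_z$ of the $j$th tautological line bundle on $P$. Where $z\neq 0$,
it generates $\mathcal F_j$. So $\sigma_z$ vanishes only over the zero
set of $z$. Over the free orbits, $\sigma_z$ and $z$ define the same subscheme.

Over the locus with stabilizer exactly $\mu_d$, the morphism
$P\arrow J/G_m$ is a fiber product of projective bundles. Indeed, near a
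point of that locus there is an invertible Laurent monomial $\varepsilon$
of weight $d$. The coordinate ring of $\mathcal A$ there has the form
$B'[\varepsilon^{\pm 1}][z]$, where $B'$ has weight zero and $z$ is the
list of coordinates whose weights are not divisible by $d$. The sheaf
$\mathcal F_j$ is then obtained, by tensoring over $k$ with $B'$, from the
$k[z]^{\mu_d}$-module of polynomials of weight $-j$ modulo $d$. Its
restriction to $z=0$ is therefore free.

Let $P_0=\{\lambda=0\}\subset P$, and let
$i^*:CH_{*+1}(P)\arrow CH_*(P_0)$ be intersection with the divisor of
$\lambda$. Given a cycle class on $P$, restrict it to the inverse image
of $J'/G_m$, and intersect with the divisors of all the $\sigma_z$,
viewed as pseudo-divisors. By Lemma \ref{eqns}, the result lives over
$H/G_m$ and can be pushed forward to $Y^\circ$. We can do the same on
$P_0$, with values in $CH_*(C^\circ)$. Taking the coefficient of the
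fundamental class gives homomorphisms
$$\Psi:CH_{b+1+|E|}(P)\arrow\Z,\qquad \Psi_0:CH_{b+|E|}(P_0)\arrow\Z.$$
Intersections with divisors commute with each other and with proper
pushforward, and so $\Psi_0\circ i^*=\Psi$.

\begin{lemma}
\label{div}
All values of $\Psi$ are multiples of $\iota(U)$. If a subvariety
$T\subset P_0$ of dimension $b+|E|$ admits a rational map to $\Sigma$,
then $\Psi_0[T]$ is a multiple of $\ind(\Sigma_{k(D)})$.
\end{lemma}

{\bf Proof. }
A value of $\Psi$ is the degree of a zero-cycle on the generic fiber
of $H/G_m\arrow Y^\circ$. The field $k(Y^\circ)$ is purely transcendental
over $k(U)$. A point of that fiber gives the nonconstant curve
$(x_i(s)/\lambda^{w_i})$ in $U$, starting at the generic point.
This proves the first statement.

For the second, the projection formula lets us compute $\Psi_0[T]$ on the
closure of the graph in $T\times\Sigma$. So $\Psi_0[T]$ is the degree of a
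zero-cycle on $\Sigma$ over $k(C^\circ)$. That field is purely
transcendental over $k(D)$.
\qed

\begin{lemma}
\label{lift}
The group $CH_*(P_0)$ is generated by the image of $i^*$ together with
the classes of subvarieties that admit a rational map to $\Sigma$.
\end{lemma}

{\bf Proof. }
For a point of $J$, let $\kappa=\max_i(\deg_s x_i)/w_i>0$. Let $x_\infty$
be the vector whose $i$th entry is the coefficient of $s^{w_i\kappa}$ in
$x_i$. By \eqref{e1} and \eqref{e2}, it lies in $C-0$. The weights of its
nonzero entries have greatest common divisor 1, so $\kappa$ is an integer.
For the same reason, $d$ divides $\kappa$ if the point has stabilizer $\mu_d$.

Stratify $J$, and hence $P$, by the following data: the number $\kappa$;
whether $x_\infty$ lies over $\Sigma$; the number $d$; the degree $e'$
of $p$; and the minimum $o$ of $L+1$ and the order of vanishing of
$F(x)$ at $t=0$. By semicontinuity, the strata of $P$ are the successive
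differences in a finite filtration by closed subsets. The strata with
$x_\infty$ over $\Sigma$ map to $\Sigma$. It suffices to show that
$i^*$ is surjective on each of the others. Indeed, we can then lift a
class on one stratum, take the closure of the lift, and subtract its
image under $i^*$. By the localization sequence, the difference comes
from the preceding closed subset, and we finish by induction.

Consider a stratum $T\subset J$ with $x_\infty$ in the smooth locus of
$C-0$. All the Laurent polynomials involve only powers of $s^d$. Since
$t^{e'}p$ is relatively prime to $t$, conditions \eqref{e3} and \eqref{e4}
amount to
$$\Xi F(x)\equiv 0 \pmod{t^{L+1-e'}},\qquad
\Xi F(x)\equiv 0\pmod p,\qquad \rho(x,\Xi)\equiv 0\pmod p,$$
where the last two congruences are between Laurent polynomials.
Let $T'$ be the scheme that parametrizes the following: a smooth
point $x_\infty$ of $C-0$; a polynomial $p$ in $s^d$, with constant term 1
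and degree exactly $e'$ in $s$; and residues of $x$ and $\Xi$ in
$\Lambda[s^{\pm d}]/(p)$ satisfying the last two congruences.
The definition of $T'$ does not involve $\lambda$. We claim that
$T\arrow T'\times\A^1_\lambda$ is a composite of equivariant affine
bundles and open immersions. (Nilpotents in the scheme structure of $T$
do not affect Chow groups.)

First, put $\hat x_i=t^{w_i\kappa}x_i$, so that $\hat x=x_\infty$ at $t=0$.
Choose the coefficients of $t^d,t^{2d},\ldots$ in $\hat x$ one at a time,
through degree $m\kappa+L$, subject to
$$\hat x_1\equiv\lambda t^\kappa\pmod{t^{\kappa+L+1}},\qquad
F(\hat x)\equiv 0\pmod{t^{m\kappa+o}}.$$
Each step is an affine bundle, because $x_1:Y\arrow\A^1$ is smooth at
$x_\infty$. We have now determined $F(x)$ modulo $t^{L+1}$. If $o\leq L$,
pass to the open subset where its order is exactly $o$.

Next, choose $\Xi$ modulo $t^{L+1}$ subject to the first congruence.
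This is a linear condition of constant rank, since either it is vacuous or the
vector $F(x)/t^o$ is nonzero at $t=0$. Finally, choose the remaining
coefficients of $x$ and $\Xi$ so as to obtain the given residues modulo $p$.
As $M\geq m\delta+L+e$, each entry still has at least $e'/d$ consecutive
powers of $s^d$ available, and these span $\Lambda[s^{\pm d}]/(p)$.
So this step is also an affine bundle. Requiring the stabilizer to be
exactly $\mu_d$ is then an open condition. The claim is proved.

The group $G=G_m/\mu_d$ acts freely on $T$. Pullback along affine bundles
and open immersions is surjective on equivariant Chow groups and commutes
with $i^*$. Since $i^*:CH^G_{*+1}(T'\times\A^1)\arrow CH^G_*(T')$ is
surjective, $i^*$ is surjective for $T/G$. By the projective bundle
formula, it is also surjective for the stratum of $P$ over $T/G$.
\qed

\begin{lemma}
\label{one}
The homomorphism $\Psi_0$ takes the value 1.
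\end{lemma}

{\bf Proof. }
Choose an $n\times(c+1)$ matrix $\xi$ of regular functions on $V$ which is
a right inverse to the Jacobian matrix of $g_0,\ldots,g_c$. The map
$(x',z)\mapsto x'+\xi(x')z$ from $V\times\A^{c+1}$ to $\A^n$ is
\'etale along $V\times 0$. Apply it to points over $\Lambda((t))$ such that
$$B \text{ maps into }\Lambda[[t]],\qquad u\in s\Lambda[[t]],\qquad
z\in t^{L_0+1}\Lambda[[t]]^{c+1},$$
and truncate the result after $t^M$. These points are parametrized by an
integral scheme, since $B$ is a smooth domain. So the closure $W$ of the
image is a $G_m$-invariant variety in the space of Laurent polynomials $x$.

Any fixed function on $V$ has bounded pole order on these points $x'$.
Since $L_0$ and $M$ are large, Taylor's formula gives the following on $W$.
\begin{enumerate}
\item[(a)] $g_i(x)\in t^{L_0+1}\Lambda[t]$ for $0\leq i\leq c$, and
\eqref{e2} holds.
\item[(b)] For $\phi$ in any finite list of polynomials fixed in
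advance, if $\phi|_V$ has degree at most $j\geq 0$ in $u$, then $\phi(x)$
has degree at most $j$ in $s$.
\end{enumerate}
The list we use consists of $h$, polynomials that generate $B$ together
with $1/h$, a polynomial restricting to $u$ times a power of $h$, and the
coefficients of $\rho$ as a polynomial in $\Xi$.

By Hensel's lemma for the \'etale map above, $W$ contains every $x$
which is a polynomial in $t$ of degree at most $M$, has $h\neq 0$ at its
constant term, and satisfies
$g_0(x)\equiv\cdots\equiv g_c(x)\equiv 0$ modulo $t^{L_0+1}$. It also
contains points involving positive powers of $s$. Therefore
\begin{equation}
\label{dimW}
\dim W\geq n(M+1)-(c+1)(L_0+1)+1.
\end{equation}

Let $Z\subset J$ be the closed subscheme where $x\in W$ and $t^ep$ divides
$t^e\rho(x,\Xi)$; the latter is a polynomial in $t$ by (b). We have
$\lambda=0$ on $Z$. At a $\Lambda$-point of $Z\cap H$, properties (a) and
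(b) say that $x$ is a morphism $\A^1_\Lambda\arrow V$ on which $B$ is
constant and $u=u(0)+\alpha s$. Here $\alpha$ is a unit, by definition of
$\mathcal A$. Divisibility forces $p=\rho(x(s),\Xi)/\rho(x(0),\Xi)$.
Conversely, all such curves starting in $C^\circ$ lie in $Z\cap H$. So, as schemes,
\begin{equation}
\label{meet}
Z\cap H\cong C^\circ\times G_m,
\end{equation}
and $G_m$ acts freely on this scheme. Let $\zeta$ be its generic point.

We now bound the dimension of $Z$ at $\zeta$ from below. Start with the
product of $W$ and the spaces of all $\Xi$ and $p$. Divisibility by
$t^ep$ takes $e$ equations and implies \eqref{e4}. By (a), condition
\eqref{e1} takes $L-L_0$ equations. Let $(\Lambda,\mathfrak m)$ be the
local ring at $\zeta$ of the resulting subscheme. We claim that
$c(L-L_0)$ further equations in $\mathfrak m$ imply \eqref{e3}.

Let $\Lambda'$ be obtained from $\Lambda[t]$ by inverting all polynomials
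which reduce to nonzero constants modulo $\mathfrak m$. This
localization does not change the quotient by any monic polynomial.
The element $h(x)$ is a unit in $\Lambda'$. The matrix
$\Theta=\Xi\,\Gamma(x)$ has determinant $pv$, with $v$ a unit in $\Lambda'$.
Since $L-L_0$ is large, the matrix $\Theta'=t^{L-L_0}\adj(\Theta)$ has
entries in $\Lambda[t]$. Its determinant is a unit times
$t^{c(L-L_0)}p^{c-1}$, which is monic of degree $c(L-L_0)$. So the
cokernel of $\Theta'$ over $\Lambda'$ is a finite $\Lambda$-module,
minimally generated by $c(L-L_0)$ elements.

Express the class of $g(x)/t^{L_0+1}$ in terms of those generators.
The coefficients lie in $\mathfrak m$, because $g(x)=0$ at $\zeta$.
Modulo these coefficients, $g(x)$ lies in
$t^{L+1}\adj(\Theta)(\Lambda')^c$. Then $h(x)\,\Xi F(x)=\Theta g(x)$
is divisible by $t^{L+1}p$. This gives \eqref{e3}, as claimed.

By \eqref{dimW}, some component of $Z$ through $\zeta$ has dimension at least
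$$(n+cN)(M+1)-(c+1)(L+1)+1=b+1+|E|.$$
So the local ring $O_{Z,\zeta}$ has dimension at least $|E|$. By
\eqref{meet} and Lemma \ref{eqns}, its maximal ideal is generated by $E$.
It is therefore regular, with $E$ as a system of parameters. Take the
component of $Z$ through $\zeta$, divide its free locus by $G_m$, and take
the closure in $P_0$. Over $J'/G_m$, the sections $\sigma_z$ cut
out on this subvariety one copy of $C^\circ$, with multiplicity one. So
$\Psi_0$ has value 1 on it.
\qed

{\bf Proof of Theorem \ref{count}. }
By Lemmas \ref{div} and \ref{lift}, every value of $\Psi_0$ lies in the
ideal of $\Z$ generated by $\iota(U)$ and $\ind(\Sigma_{k(D)})$. By Lemma
\ref{one}, that ideal contains 1.
\qed

\section{Extending isomorphisms}
\label{extend}

Theorems \ref{cyl} and \ref{count} combine to give the general result.

\begin{theorem}
\label{main}
Let $(X,D)$ be a pair over any field $k$. Suppose that some prime number
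divides both $\iota(X-D)$ and $\ind(\Sigma_{k(D)})$. For smooth $D$, this
just says that $\iota(X-D)\neq 1$. Then every automorphism of $X-D$
extends to $X$. Likewise, for any pair $(X',D')$ with $D'$ smooth, every
isomorphism $X-D\arrow X'-D'$ extends to an isomorphism $X\arrow X'$.
\end{theorem}

{\bf Proof. }
By Theorem \ref{count}, the cone at infinity of $(X,D)$ contains no
principal cylinder. The hypothesis also excludes $k(D)$-points of
$\Sigma$. Now apply Theorem \ref{cyl}.
\qed

\begin{corollary}
\label{chow}
Let $(X,D)$ be a pair with $X$ and $D$ smooth, and let $U=X-D$.
The conclusions of Theorem \ref{main} hold if $CH_0(U_K)\neq 0$ for some
extension field $K$ of $k$. In particular, they hold in each of these cases.

(1) $\ind(D)\neq\ind(X)$; for example, $X$ has a rational point and $D$
has no zero-cycle of degree 1.

(2) $k=\R$, and $U(\R)$ has a compact connected component.
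\end{corollary}

{\bf Proof. }
Suppose that $\iota(U)=1$. A nonconstant morphism from $\A^1$ to an affine
variety is finite, and the origin is rationally equivalent to zero on
$\A^1$. Pushing forward shows that the generic point has class zero in
$CH_0(U_{k(U)})$. Let $z$ be a closed point of $U_K$, with residue field
$K'$. Since $U$ is smooth, we can specialize the generic point to
$z$ after extending scalars to $K'$ \cite[section 20.3]{Fulton}. So $z$ has
class zero over $K'$, and hence over $K$ by pushforward. Thus
$CH_0(U_K)=0$ for all $K$.

In case (1), the degree gives a nonzero homomorphism
$CH_0(U)\arrow\Z/\ind(D)$. In case (2), count the real points of a
zero-cycle on the compact component modulo 2, as in \cite{CTI}. This
respects rational equivalence, since a rational function on a smooth
real curve changes sign an even number of times on each circle.
\qed

For $n\geq 2$, view projective $n$-space over the real numbers, complex
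numbers, or quaternions as the real affine variety of Hermitian projection
matrices of rank one. The octonionic plane has a similar description. Together
with the spheres, these are the compact symmetric spaces of rank one.

\begin{corollary}
\label{real}
Let $(X,D)$ be a real pair with $X$ and $D$ smooth and with $U(\R)$ compact
and nonempty. Then $\Aut(U)$ is a compact Lie group. The automorphism group
of the sphere $x_0^2+\cdots+x_n^2=1$ is $O(n+1)$ for all $n\geq 1$.
For each of the projective spaces above, the automorphism group as a real
affine variety is the isometry group.
\end{corollary}

{\bf Proof. }
By Corollary \ref{chow}, $\Aut(U)$ is the group of real points of an
algebraic subgroup of $GL(H^0(X,jD))$ for large $j$. It preserves the
supremum norm on the Zariski dense set $U(\R)$, so it is compact.

For the sphere, take $X$ to be the projective quadric. In the other cases,
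take the projective variety of rank-one Hermitian matrices, with $D$
defined by the trace. Over the complex numbers, $X$ is then a Veronese
variety, a Segre variety, a Grassmannian of 2-planes, or the Cayley plane,
each embedded by a complete linear system. The divisor $D$ is smooth and
homogeneous \cite{Akhiezer}. So in all cases $\Aut(U)$ is a compact group
of affine transformations of the ambient affine space. It contains the
isometry group, which acts irreducibly about the center of mass. So it
preserves that center and the Euclidean metric, and it equals the
isometry group.
\qed

\section{Anisotropic affine quadrics}
\label{quadrics}

We now remove the hypotheses on the Witt index and on regularity from
\cite[Theorem 2.3]{Totaro}. For a vector space $V$ with a quadratic form,
$PGO(V)$ is the group of projective transformations preserving the form
up to a scalar. The stabilizer in it of a subspace $W$ is
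$PGO(W\subset V)$.

\begin{theorem}
\label{quadric}
Let $q$ be an anisotropic quadratic form on a vector space $W$ of dimension
at least 2 over any field $k$. Let $f$ be any polynomial of degree 2 on
$W$ with quadratic part $q$, and give $V=W\oplus k$ the quadratic form
that homogenizes $f$. Then
$$\Aut(\{f=0\})=PGO(W\subset V),\qquad \Aut(\P(W)-\{q=0\})=PGO(W).$$
\end{theorem}

{\bf Proof. }
The polynomial $q$ is irreducible. So both affine varieties come from
pairs with boundary $Q=\{q=0\}\subset\P(W)$. For the first, the cone at
infinity is $\{q=0\}\subset W$, whatever the lower-order terms of $f$ may be.
An automorphism that extends to the projective closure preserves $O(1)$
and so is linear. Thus we only have to prove extension.

Suppose first that the polar bilinear form of $q$ is not zero, and let
$W_0\neq W$ be its radical. Then $\Sigma=Q\cap\P(W_0)$ is not all of $Q$,
so $k(Q)$ is separable over $k$. In characteristic other than 2,
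$\Sigma$ is empty. In characteristic 2, the form on $W_0$ is
$\sum a_ix_i^2$, with the $a_i$ linearly independent over $k^2$. They remain
independent over the squares in any separable extension of $k$, and in
particular in any extension of $k(Q)$ of odd degree. So
$\ind(\Sigma_{k(Q)})$ is even in all cases.

An anisotropic form stays anisotropic over purely transcendental extensions
and, by Springer's theorem, over extensions of odd degree
\cite[Corollary 18.5]{EKM}. So $\iota(X-Q)$ is even for any pair $(X,Q)$
with $X$ rational. Theorem \ref{main} now settles the case $X=\P(W)$.
For the affine quadric, choose $v\in W-W_0$. The quadric $\{q=q(v)\}$
has the smooth rational point $v$, and so it is rational. By Theorem
\ref{count}, its cone at infinity contains no principal cylinder.
The quadric $\{f=0\}$ has the same cone at infinity, and so Theorem
\ref{cyl} applies to it.

It remains to treat the case where $k$ has characteristic 2 and
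$q=\sum a_ix_i^2$, with the $a_i$ independent over $k^2$. Here we argue
directly. Choose $k^2$-linear maps $\pi_i:k\arrow k^2$ with
$\pi_i(a_j)=\delta_{ij}$. Define additive operators $\psi_i$ on $k[x]$ by
$\psi_i(\gamma x^{2\alpha})=\pi_i(\gamma)^{1/2}x^\alpha$, letting
$\psi_i$ kill the monomials with an odd exponent. For polynomials
$G$, $G'$, and $y_j$, we have
$$\psi_i(G^2G')=G\psi_i(G'),\qquad \deg\psi_i(G)\leq\tfrac12\deg G,\qquad
\psi_i(q(y))=y_i.$$

An automorphism of $\P(W)-Q$ is given by relatively prime forms $y_i$ of
some degree $d$. As $q(y)$ has no zeros off $Q$, it equals $\gamma q^d$
with $\gamma\in k^*$. Then each $y_i=\psi_i(\gamma q^d)$ is divisible by
$q^{\lfloor d/2\rfloor}$, and so $d=1$.

Now write $f=q+l+c$, with $l$ linear and $c$ constant. Represent an
automorphism of $\{f=0\}$ by polynomials $y_i$ whose maximum degree $d$
is as small as possible. Then $f(y)=Gf$ for some polynomial $G$. We must show that $d\leq 1$.

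If $l\neq 0$, choose coordinates with $l=x_1$. Multiply the equation
$f(y)=Gf$ by $f$ and apply $\partial=\partial/\partial x_1$. The result is
$$q(y)=\partial\big(f\cdot(l(y)+c)\big)+f^2\,\partial G.$$
Applying $\psi_i$ shows that $y_i$ is congruent modulo $f$ to a
polynomial of degree at most $(d+1)/2$. So $d\leq 1$.

If $l=0$, let $z$ represent the inverse automorphism, with $f(z)=G'f$.
Write $z(y(x))=x+fw$ for a vector $w$ of polynomials. Applying $f$ gives
$G'(y)Gf=f+f^2q(w)$. So $G$ is a unit modulo $f$. The units of $k[x]/(f)$
are constant, since its graded ring $k[x]/(q)$ is a domain. Therefore
$G=\gamma+fG''$ with $\gamma\in k^*$, and $q(y)=c+\gamma f+f^2G''$.
Applying $\psi_i$ gives $y_i\equiv\psi_i(c+\gamma f)$ modulo $f$, and again
$d\leq 1$.
\qed

Totaro showed that both groups are infinite-dimensional if $q$ is
isotropic and $W$ has dimension at least 3 \cite[Lemma 1.1]{Totaro}.
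So, in those dimensions and over any field, anisotropy is necessary and
sufficient for all automorphisms to be linear.

\section{When can an automorphism fail to extend?}
\label{questions}

Some condition on the singularities of $D$ is needed in Theorem \ref{main}.
Let $\mathcal D$ be a central division algebra of degree 3 over $k$. Take
$X=\P(\mathcal D)=\P^8$, and let $D$ be the irreducible cubic defined by the
reduced norm. The algebra remains a division algebra over extensions of
degree prime to 3. So 3 divides $\ind(D)$, and $CH_0(X-D)\neq 0$.
But inversion is a nonlinear automorphism of $X-D$. In this example
$\Sigma$ is the locus of elements of rank one, and it has a point over
$k(D)$.

For smooth $D$, we have shown that an automorphism which does not extend
forces $D$ to have a zero-cycle of degree 1 over $k(X)$. The proof does not
give a rational point, because the cycles in Lemma \ref{lift} need not be
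effective. We leave the following question open.

\begin{question}
Let $(X,D)$ be a pair with $D$ smooth, and suppose that some automorphism
of $X-D$ does not extend to $X$. Is there a rational map from $X$ to $D$?
More strongly, does $X-D$ have a nontrivial $G_a$-action?
\end{question}

For the quadrics of section \ref{quadrics} with $\dim W\geq 3$, both answers
are positive. Theorem \ref{quadric} shows that $q$ must be isotropic, and
the proof of \cite[Lemma 1.1]{Totaro} then provides the action.

\end{document}
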